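# Localization of Random Surfaces with Polynomial Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the conjecture of Brascamp, Lieb and Lebowitz that a lattice random surface in three or more dimensions has bounded fluctuations for essentially every even potential. Existing finite-volume results assume that the potential is convex, nearly convex, or monotone, which excludes deep double wells. We prove the conjecture on even tori for every even polynomial potential of degree at least four, at every temperature, once the dimension exceeds a threshold that depends only on the degree. The potential may be altered arbitrarily, subject to smoothness, on a bounded interval, and its lower-order part may vary with the lattice direction. The proof predicts the heights on one side of a hyperplane from the heights on the other side, using deconvolution and moment matching. Reflection positivity then converts the prediction error into a variance bound. In the remaining dimensions we obtain a weaker, sublinear bound on the variance.

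## 1 Introduction

Gradient random surfaces are the standard lattice models for interfaces and anharmonic crystals. They assign a real height to each site and penalize the differences between neighboring heights. A quadratic penalty gives the Gaussian free field, whose variance stays bounded as the system grows in dimensions $d\ge3$. This property is called *localization*. Brascamp et al. (1975) conjectured that localization holds for every even potential $U$ such that $e^{-pU}$ is integrable for all $p>0$; see also Velenik (2006, Open Problem 1).

We work on the torus $\mathbb T=(\mathbb Z/L\mathbb Z)^d$, with $d\ge2$ and $L\ge4$ even. The surface $\phi$ is pinned by $\phi_0=0$ and has density proportional to
$$
\exp\Big\{-\sum_{x\in\mathbb T}\sum_{j=1}^d U_j(\phi_{x+e_j}-\phi_x)\Big\},\tag{1}
$$
where $e_1,\dots,e_d$ are the coordinate vectors. For an integer $q\ge3$, let $\mathcal U_q$ be the class of even $C^4$ functions that agree with a monic polynomial of degree $q$ on some half-line $[t_0,\infty)$. There is no condition on the number, position or depth of the wells. A common positive leading coefficient can be removed by rescaling the heights, so the examples in Table 1 are covered at every inverse temperature $\beta>0$.

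| Potential | Description | $q$ |
|---|---|---|
| $\beta(t^2-1)^2$ | Double well | 4 |
| $\beta t^2(t^2-1)^2$ | Triple well | 6 |
| $\beta\{\lvert t\rvert^3+V(t)\}$, even and $C^4$, $V$ of compact support | Arbitrary wells | 3 |

*Table 1: Potentials that belong to $\mathcal U_q$ after rescaling.*

Our main result is the following.

**Theorem 1.** *For each integer $q\ge3$ there is a number $d_0(q)$ such that, for all $d\ge d_0(q)$ and all $U_1,\dots,U_d\in\mathcal U_q$, model (1) satisfies*
$$
\sup_{L\ \mathrm{even}}\ \max_{x\in\mathbb T}\ \mathrm{Var}(\phi_x)<\infty .
$$

The threshold does not depend on the temperature or on the shape of the wells, so Theorem 1 also applies at any phase transitions that the model may have. However, our value of $d_0(q)$ is very large, and we do not prove localization for $3\le d<d_0(q)$. There we have the following bound, in which $|x|$ is the $\ell^\infty$ distance on the torus from $x$ to the origin.

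**Theorem 2.** *For all $d\ge2$ and $U_1,\dots,U_d\in\mathcal U_q$ there are constants $C,\gamma>0$ such that $\mathrm{Var}(\phi_x)\le C|x|^{1-\gamma}$ for all even $L$ and all $x\in\mathbb T$.*

The double well illustrates the difficulty. Take signs $\sigma_1,\dots,\sigma_L$ with sum zero, and let
$$
\phi_x=\sigma_1+\dots+\sigma_{x_1}+\{(x_2+\dots+x_d)\bmod 2\}.
$$
Every gradient is $\pm1$, so each such surface is a ground state. Yet for typical signs the height is a random walk bridge, with variance of order $L$ in every dimension. A proof of localization must show that entire layers cannot choose their slopes independently in this way, even when the slopes are very small.

Localization is known under several structural assumptions. Brascamp et al. (1975) treat uniformly convex potentials. On the torus, Magazinov and Peled (2022) allow convex potentials with $U''>0$ almost everywhere, including $t^4$, and Dario (2023) allows convex potentials of superquadratic growth with flat pieces. Cotar and Deuschel (2012) and Adams et al. (2016) analyze non-convex models, but in perturbative regimes. Biskup and Kotecký (2007), Biskup and Spohn (2011), and Brydges and Spencer (2012) take $e^{-U}$ to be a mixture of centered Gaussian densities, which forces a single well.

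The closest finite-volume result is that of Sellke (2024), who proves localization for all $d\ge3$ when $U'(t)\ge\min\{\varepsilon t,(1+\varepsilon)/t\}$ for $t>0$. Buchholz et al. (2026) obtain Brascamp–Lieb inequalities and Gaussian scaling limits, again under a monotonicity assumption. These results hold in low dimensions, but they do not apply to a potential with more than one well. The infrared bound of Fröhlich et al. (1976) is also unavailable: it uses reflection positivity across bonds, for which one needs $e^{-U}$ to be positive definite.

Our argument makes quantitative an idea from the study of the global Markov property. When the edge weight can be inverted, the Gibbs equations recover the law of one layer from the preceding layers (Kuik, 1988; Goldstein et al., 1990). The recent preprint arXiv:2612.26587 uses this principle for compact spins. For unbounded heights the inversion is unstable, and our main task is to control that instability.

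Section 2 reduces localization to a prediction problem. Section 3 constructs the predictors, and Section 4 discusses the remaining cases. All proofs are in the Appendix.

## 2 Localization via Prediction

The reduction uses two consequences of reflection through hyperplanes of sites: exponential moments for the gradients, and conditional independence of the two sides of a hyperplane. Throughout, $U_1,\dots,U_d\in\mathcal U_q$. Constants $C$ may change from line to line and may depend on $d$, the potentials and other fixed parameters. They never depend on $L$, on the heights, or on the index $n$ below. The law of the height differences does not depend on which vertex is pinned, so we move that vertex whenever convenient.

### 2.1 Exponential Moments

For a set $\mathcal B$ of edges, let $\mathcal E(\mathcal B)=\sum_{\{x,y\}\in\mathcal B}|\phi_x-\phi_y|^q$.

**Proposition 1.** *For each $\theta\in(0,1)$ there is a constant $C$ such that $\mathbb E\exp\{\theta\,\mathcal E(\mathcal B)\}\le C^{|\mathcal B|}$ for every $\mathcal B$.*

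We mostly apply this to the edges of the cube $x+[-1,1]^d$, whose energy we denote by $\mathcal E_x$. In high dimensions, one large height difference forces large differences on many nearby edges. Proposition 1 therefore gives a single difference much lighter tails than $e^{-|t|^q}$.

### 2.2 Prediction Across a Hyperplane

Fix a direction $j$ and a site $x$. We regard the height $s=\phi_{x-e_j}$ as hidden. We observe $\phi_x$ and the heights $a_1,\dots,a_m$ at the other $m=2d-1$ neighbors of $x$. A *predictor* is a measurable function $F$ of the differences $a_i-\phi_x$, and its *residual* at $x$ is
$$
N_x=s-\phi_x-F .
$$
We do not need $N_x$ to be small. We need only that its average over a large part of a hyperplane be small.

**Definition 1.** Let $A,K>0$. Model (1) is *$(A,K)$-predictable* if there are constants $C,r,n_0$ and, for each direction, predictors $F_n$, $n\ge n_0$, whose residuals satisfy
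$$
\mathbb E N_x^2\le Ce^{2Kn},\qquad |\mathbb E N_xN_{x'}|\le Ce^{-2An}\quad\text{for }|x-x'|>r,\tag{2}
$$
for all even $L\ge r$.

**Proposition 2.** *If model (1) is $(A,K)$-predictable and $\alpha=A/(A+K)$, then*
$$
\mathrm{Var}(\phi_x)^{1/2}\le C\sum_{k\ge0:\ 2^k\le|x|}2^{k\{1-\alpha(d-1)\}/2}.
$$
*In particular, the surface is localized if $\alpha(d-1)>1$.*

The exponent $\alpha$ comes from balancing bias against variance. The mean slope across a patch of side $\ell$ has variance at most $C\ell^{-\alpha(d-1)}$. Reflection positivity shows that summing over $\ell$ consecutive layers multiplies this bound by at most $\ell$.

## 3 Construction of the Predictors

Write $w=e^{-U_j}$, and let $w_1,\dots,w_m$ be the weights of the $m$ observed edges at $x$. Given all other heights, $\phi_x$ has density
$$
Z^{-1}f(t)\,w(s-t),\qquad f(t)=\prod_{i=1}^m w_i(t-a_i),\qquad Z=\int f(t)w(s-t)\,dt.\tag{3}
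$$
The function $f$ is observed, and $s$ is an unknown parameter. We first find a conditionally unbiased predictor, and then modify it to have a controlled variance.

### 3.1 Unbiased Prediction via Deconvolution

For $f\in C^4(\mathbb R)$, let $\|f\|_*=\sum_{l=0}^4\int|f^{(l)}(t)|e^{|t|}\,dt$.

**Proposition 3.** *Let $w=e^{-U}$ with $U\in\mathcal U_q$. There is a linear map $T$, defined for $\|f\|_*<\infty$ and commuting with translations, such that $|Tf(t)|\le C\|f\|_*e^{|t|}$ and*
$$
\int Tf(t)\,w(s-t)\,dt=\int f(t)\,(s-t)\,w(s-t)\,dt\qquad\text{for all }s\in\mathbb R.\tag{4}
$$

By (3) and (4), the predictor
$$
F=Tf(\phi_x)/f(\phi_x)\tag{5}
$$
has the same conditional mean as $s-\phi_x$. However, the Fourier transform of $w$ may have zeros, in which case $Tf$ need not decay. Since $f$ decays rapidly, we have no bound on the variance of $F$. Truncating $F$ gives some exponent $\alpha>0$, which suffices for Theorem 2.

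### 3.2 Bias Reduction via Moment Matching

For Theorem 1 we replace each tail of $Tf$ by a function on a bounded interval with the same first $n$ moments against $w$. Polynomial approximation is a familiar tool for bias reduction in functional estimation (e.g., Cai and Low, 2011). We use it in the following form.

**Proposition 4.** *There is a constant $K_0=K_0(q)$, and for each $A>0$ a constant $\varepsilon=\varepsilon(q,A)>0$, with the following property. Let $n\ge1$ and $R=n^{1/q}$. To each measurable $\nu$ with $|\nu(t)|\le Me^{-|t|^q/2}$ one can assign, linearly in $\nu$, a function $\nu_n$ supported on $[R,2R]$ such that $|\nu_n|\le Me^{K_0n}$ and*
$$
\Big|\int(\nu-\nu_n)(t)\,B(t)\,dt\Big|\le Me^{-An}
$$
*for every entire function $B$ satisfying $|B(z)|\le\exp\{\varepsilon(n+|z|^q)\}$.*

We apply Proposition 4 to the likelihood ratio $B(t)=w(t-s)/w(t)$. It has the required growth whenever the hidden height is within a small multiple of $R$ of the center of the observed heights. In high dimensions, Proposition 1 makes the opposite event negligible.

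**Proposition 5.** *There is a constant $K_2=K_2(q)$, and for each $A>0$ a number $d_1(q,A)$, such that model (1) is $(A,K_2d)$-predictable whenever $d\ge d_1(q,A)$.*

The variance exponent grows linearly in $d$, but so does the dimension of the hyperplane over which we average. A fixed large $A$ is therefore enough for Theorem 1.

## 4 Discussion and Future Work

We have shown that polynomial potentials localize on high-dimensional even tori, whatever the structure of their wells. The proof does not identify the phases of the model. It uses no correlation inequality and no symmetry between lattice directions.

Three parts of the conjecture are not addressed by Theorem 1. The first is low dimension. Proposition 2 holds for all $d$, so localization in $d=3$ would follow from predictors with $A>K$. The second is potentials with irregular tails, for which the likelihood ratio in Section 3.2 is not analytic. The third is zero boundary conditions, the setting of the original conjecture. The predictors are local and remain meaningful there, but Propositions 1 and 2 use reflections through every lattice hyperplane.

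## Appendix A. Proofs

We first record the standard reflection structure. Fix a direction $j$, and let $\mathcal F$ be generated by the heights on the hyperplanes $x_j=0$ and $x_j=L/2$. Given $\mathcal F$, the two halves of the torus are independent. Their conditional laws are mirror images, because the potentials are even. Hence, if $G$ is a square-integrable function of the height differences in one closed half and $G^*$ is its reflection, then
$$
\mathbb E[GG^*]=\mathbb E\big[\mathbb E(G\mid\mathcal F)^2\big]\ge0.\tag{6}
$$

Property (6) and its translates imply the *chessboard estimate* (Fröhlich et al., 1978; Biskup, 2009; for gradient fields, Miłoś and Peled, 2015, Section 3). Let $g\ge0$ be a function of the height differences in a unit cube, invariant under the coordinate reflections of that cube, and let $g_Q$ be its translate to the unit cube $Q$. Then, for any set $\mathcal Q$ of unit cubes,
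$$
\mathbb E\prod_{Q\in\mathcal Q}g_Q\le\Big(\mathbb E\prod_{\text{all }Q}g_Q\Big)^{|\mathcal Q|/L^d}.\tag{7}
$$

**Proof (Proposition 1).** Let $g_Q=\exp\{\theta2^{1-d}\mathcal E(Q)\}\ge1$, where $\mathcal E(Q)$ is the energy of the edges of $Q$. Each edge lies in $2^{d-1}$ unit cubes. Thus $\mathbb E\prod_{\text{all }Q}g_Q=\mathcal Z'/\mathcal Z$, where $\mathcal Z$ is the normalizing constant of (1) and $\mathcal Z'$ is the same integral with weights $e^{-U_j(t)+\theta|t|^q}$.

These weights are bounded and integrable. Integrating along a spanning tree and bounding the other weights by their suprema gives $\mathcal Z'\le C^{L^d}$. Restricting all heights to $[-1/2,1/2]$ gives $\mathcal Z\ge C^{-L^d}$. Now apply (7) to the at most $2^{d-1}|\mathcal B|$ cubes that contain an edge of $\mathcal B$. ∎

**Proof (Proposition 2).** Tori with $L<r$ are covered by Proposition 1, so let $L\ge r$. Fix a direction $j$ and a nonempty set $\Gamma\subset(\mathbb Z/L\mathbb Z)^{d-1}$. Let $\Phi_t$ be the mean of $\phi$ over the sites with $x_j=t$ whose other coordinates lie in $\Gamma$, and put $D(t)=\mathbb E(\Phi_t-\Phi_0)^2$.

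*Two layers.* Given $\mathcal F$, the variables $\Phi_{-1}$ and $\Phi_1$ are independent and identically distributed. Hence $D(2)=2\,\mathbb E\,\mathrm{Var}(\Phi_{-1}\mid\mathcal F)$. The mean of the residuals $N_x$ over the copy of $\Gamma$ in layer $0$ equals $\Phi_{-1}$ minus a function of layers $0$ and $1$. That function is conditionally independent of $\Phi_{-1}$. Therefore, by (2) and the Cauchy–Schwarz inequality for nearby pairs,
$$
D(2)\le2\,\mathbb E\Big(\frac1{|\Gamma|}\sum_xN_x\Big)^2\le C\Big(\frac{e^{2Kn}}{|\Gamma|}+e^{-2An}\Big).
$$
Taking $n=\max\{n_0,\lceil\log|\Gamma|/(2A+2K)\rceil\}$ gives $D(2)\le C|\Gamma|^{-\alpha}$.

*Many layers.* For $1\le t\le L/2-1$, apply (6) to $G=\Phi_{t+1}-\Phi_{t-1}$. By translation invariance,
$$
0\le2\,\mathbb E(\Phi_{t+1}-\Phi_{t-1})(\Phi_{-t-1}-\Phi_{-t+1})=2D(2t)-D(2t+2)-D(2t-2).
$$
So $t\mapsto D(2t)$ is concave on $\{0,\dots,L/2\}$ and vanishes at $0$. It follows that
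$$
D(2t)\le|t|\,D(2)\le C|t|\,|\Gamma|^{-\alpha},\qquad|t|\le L/2.\tag{8}
$$

*Chaining.* Let $\Lambda\subset\mathbb T$ be a product set whose factors each have at least $2^k$ points, and let $|t|\le2^k\le L/2$. By (8) and the triangle inequality, the means of $\phi$ over $\Lambda$ and over $\Lambda+2te_j$ differ in $L^2$ by at most $Cb_k$, where $b_k=2^{k\{1-\alpha(d-1)\}/2}$.

Let $x\ne0$, and let $k_*$ be the largest integer with $2^{k_*}\le|x|$. For $k\le k_*$, put $J_k=\{0,2,\dots,2^{k+1}-2\}$. This set has $2^k$ distinct points modulo $L$, and $J_{k+1}=J_k\cup(J_k+2^{k+1})$. Enlarging one factor at a time shows that the means over $J_k^d$ and $J_{k+1}^d$ differ in $L^2$ by at most $Cb_k$. Since $J_0^d=\{0\}$, the mean over $J_{k_*}^d$ is within $C\sum_{k<k_*}b_k$ of $\phi_0$.

Write $x=2x'+x''$ with $x''\in\{0,1\}^d$ and $|x'_j|\le2^{k_*}$. In the same way, the mean over $2x'+J_{k_*}^d$ is within $C\sum_{k<k_*}b_k$ of $\phi_{2x'}$. Translating in one direction at a time shows that these two means differ by at most $Cb_{k_*}$. Finally, $\|\phi_x-\phi_{2x'}\|_2\le C=Cb_0$ by Proposition 1. ∎

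**Proof (Proposition 3).** The function $W(z)=\int w(t)e^{-zt}\,dt$ is even and entire, has order at most $q/(q-1)<2$, and satisfies $W(0)>0$. By Hadamard's theorem, $W(z)=W(0)\prod_k(1-z^2/z_k^2)$ with $\sum_k|z_k|^{-2}<\infty$. Hence
$$
\frac{W'(z)}{W(z)}=\sum_k\frac1{z_k^2}\Big(\frac{z^2}{z-z_k}+\frac{z^2}{z+z_k}-2z\Big).
$$
Write $z=\eta+i\xi$. The integral of $|z-\zeta|^{-1}(1+\xi^2)^{-1}$ over the strip $0<\eta<1$ is bounded uniformly in $\zeta\in\mathbb C$. So $|W'/W|(1+\xi^2)^{-2}$ is integrable over the strip, and therefore over some line $\mathrm{Re}\,z=\eta\in(0,1)$.

On this line define
$$
Tf(t)=-\frac1{2\pi}\int_{\mathbb R}\hat f(z)\,\frac{W'(z)}{W(z)}\,e^{zt}\,d\xi,\qquad\hat f(z)=\int f(v)e^{-zv}\,dv.
$$
Four integrations by parts give $|\hat f(z)|\le C\|f\|_*(1+\xi^2)^{-2}$, which proves the bound on $Tf$. The map $T$ commutes with translations, and it preserves real functions by conjugate symmetry.

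Since $\int e^{zt}w(s-t)\,dt=e^{zs}W(z)$, Fubini's theorem shows that the left side of (4) equals $-(2\pi)^{-1}\int\hat f(z)W'(z)e^{zs}\,d\xi$. As $-W'$ is the transform of $t\,w(t)$, Fourier inversion gives the right side of (4). ∎

**Proof (Proposition 4).** We may take $M=1$. Let $\ell_i$ be the Legendre polynomials, and set $p_i(t)=\ell_i(2t/R-3)$. Define
$$
\nu_n=\mathbf 1_{[R,2R]}\sum_{i=0}^n\frac{2i+1}{R}\Big(\int\nu\,p_i\Big)p_i .
$$
By orthogonality, $\nu-\nu_n$ integrates every polynomial of degree at most $n$ to zero.

For real $y$ we have $|\ell_i(y)|\le(1+2|y|)^i$, and $|\ell_i|\le1$ on $[-1,1]$. Choose $c_1=c_1(q)$ with $\log(7+4v)\le c_1+v^q/4$ for $v\ge0$. Since $R^q=n$, for $i\le n$ we get
$$
|p_i(t)|\le(7+4|t|/R)^n\le\exp(c_1n+|t|^q/4).
$$
Thus $|\int\nu p_i|\le e^{c_1n}\int e^{-|t|^q/4}\,dt$. Consequently, there is $K_0=K_0(q)$ with
$$
\sup|\nu_n|\le e^{K_0n},\qquad\int(|\nu|+|\nu_n|)\,e^{|t|^q/4}\,dt\le e^{K_0n}.
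$$

Put $\lambda=e^{A+K_0+1}$ and $\varepsilon=\lambda^{-q}/4$. Let $B_n$ be the Taylor polynomial of $B$ at zero of degree $n$. Cauchy's estimate on the circle of radius $\lambda|t|$ gives
$$
|B(t)-B_n(t)|\le\sum_{i>n}\lambda^{-i}\exp(\varepsilon n+|t|^q/4)\le\lambda^{-n}\exp(n+|t|^q/4).
$$
Hence $|\int(\nu-\nu_n)B|=|\int(\nu-\nu_n)(B-B_n)|\le\lambda^{-n}e^{(K_0+1)n}=e^{-An}$. ∎

The remaining proofs share some estimates on (3). Let $H(t)=\sum_{i=1}^m|t-a_i|^q$. We measure all heights from the unique minimizer of $H$, and write $S=H(0)$. This origin is a translation-equivariant function of the $a_i$, so functions of the recentered $\phi_x,a_1,\dots,a_m$ are predictors. We have
$$
S\le H(t),\qquad m|t|^q\le2^{q-1}\{H(t)+S\}\le2^qH(t),\qquad H(\phi_x)\le\mathcal E_x.\tag{9}
$$

Fix $\delta\in(0,1/4)$. The definition of $\mathcal U_q$ gives
$$
f(t)\ge C^{-1}e^{-(1+\delta)H(t)},\qquad|f^{(l)}(t)|\le Ce^{-(1-\delta)H(t)}\quad(0\le l\le4).\tag{10}
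$$
By (9), $H(t)\ge(1-\delta)S+\delta2^{-q}|t|^q$. Also $H(t)\le(1+\delta)S+cm|t|^q$ for some $c=c(q,\delta)$. Inserting these bounds in (10) and using Proposition 3, we obtain
$$
|Tf(t)|\le Ce^{-(1-2\delta)S+|t|},\qquad f(t)\ge C^{-1}e^{-(1+3\delta)S-2cm|t|^q}.\tag{11}
$$

Finally, let $\bar N_x$ be the conditional mean of a square-integrable residual $N_x$ given all heights other than $\phi_x$. If $x,x'$ are distinct and not adjacent, then $\phi_x$ and $\phi_{x'}$ are independent given the remaining heights, and neither enters the other's residual. Therefore
$$
\mathbb E N_xN_{x'}=\mathbb E\bar N_x\bar N_{x'}.\tag{12}
$$

**Proof (Proposition 5).** Take $\delta=1/40$, so that $c$ depends only on $q$. Write $u=Tf$, $M=e^{-(1-2\delta)S}$ and $R=n^{1/q}$.

*The predictor.* Let $\nu^\pm(t)=u(\pm t)w(t)\mathbf 1\{t>R\}$. By (11), $|\nu^\pm(t)|\le CMe^{-|t|^q/2}$. With $\nu_n^\pm$ as in Proposition 4, define
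$$
u_n(t)=u(t)\quad(|t|\le R),\qquad u_n(\pm t)=\nu_n^\pm(t)/w(t)\quad(t>R),
$$
and let $F_n=u_n(\phi_x)/f(\phi_x)$.

*The variance.* The function $u_n$ vanishes outside $[-2R,2R]$, and on that interval $1/w\le C\exp(2^{q+1}n)$. So $|u_n|\le CMe^{K_1n}$ with $K_1=K_0+2^{q+1}$. By (11) and $m<2d$,
$$
|F_n|\le Ce^{S/8}e^{K_2dn},\qquad K_2=K_1+2^{q+2}c.
$$
The constant $K_2$ depends only on $q$. Since $S\le\mathcal E_x$, Proposition 1 gives $\mathbb EN_x^2\le Ce^{2K_2dn}$.

*The bias.* By (3) and (4), $\bar N_x=I/Z$, where
$$
I=\int(u-u_n)(t)\,w(s-t)\,dt=\sum_\pm\int_R^\infty(\nu^\pm-\nu_n^\pm)(t)\,\frac{w(t\mp s)}{w(t)}\,dt.
$$
Restricting the integral for $Z$ to $[0,1]$ and using (11) gives
$$
Z\ge C^{-1}\exp\{-(1+3\delta)S-2|s|^q\}.\tag{13}
$$
Let $\varepsilon=\varepsilon(q,A)$ be as in Proposition 4, and put $\rho=\min\{1/2,\ \varepsilon/(q2^q)\}$. Let $P$ be the monic polynomial that agrees with $U_j$ on $[t_0,\infty)$. Choose $n_0$ so that for $n\ge n_0$ we have $R\ge2t_0$ and $|P'(\zeta)|\le2q\max(|\zeta|,R)^{q-1}$ for all $\zeta\in\mathbb C$.

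Suppose first that $|s|\le\rho R$. For $t\ge R$, the ratio $w(t\mp s)/w(t)$ agrees with the entire function $B(z)=\exp\{P(z)-P(z\mp s)\}$. Moreover,
$$
|P(z)-P(z\mp s)|\le2q\rho(|z|+R)^q\le\varepsilon(n+|z|^q).
$$
Proposition 4 then gives $|I|\le CMe^{-An}$.

Suppose next that $|s|>\rho R$, so that $n<\rho^{-q}|s|^q$. The bounds on $u$ and $u_n$ give
$$
|I|\le CM(e^{|s|}+e^{K_1n})\le CMe^{-An}\exp\big\{|s|^q+(A+K_1)\rho^{-q}|s|^q\big\}.
$$
Combining the two cases with (13), we have for all $s$
$$
|\bar N_x|\le Ce^{-An}\exp(S/8+K_3|s|^q),\qquad K_3=3+(A+K_1)\rho^{-q}.\tag{14}
$$
The constant $K_3$ depends only on $q$ and $A$.

*The role of the dimension.* The sites $x$ and $x-e_j$ are joined in $x+[-1,1]^d$ by $2(d-1)$ edge-disjoint paths of length three. Hence $2(d-1)|s-\phi_x|^q\le3^{q-1}\mathcal E_x$. By (9), also $m|\phi_x|^q\le2^q\mathcal E_x$. It follows that
$$
|s|^q\le2^{q-1}\big(|s-\phi_x|^q+|\phi_x|^q\big)\le6^q\mathcal E_x/d.
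$$
For $d\ge d_1(q,A):=8\cdot6^qK_3$, (14) therefore gives $|\bar N_x|\le Ce^{-An}e^{\mathcal E_x/4}$. Proposition 1 with $\theta=1/2$ yields $\mathbb E\bar N_x^2\le Ce^{-2An}$. The second bound in (2) now follows from (12) and the Cauchy–Schwarz inequality. ∎

**Proof (Theorem 1).** Take $A=3K_2$ and $d_0(q)=\max\{4,d_1(q,A)\}$. For $d\ge d_0(q)$, Proposition 5 gives predictability with $\alpha=3/(d+3)$. Then $\alpha(d-1)\ge9/7>1$, and Proposition 2 applies. ∎

**Proof (Theorem 2).** Let $F$ be the predictor (5), and write $h=H(\phi_x)$ for the energy of the $m$ observed edges. By (9), $|\phi_x|\le2h^{1/q}$. So (10) and (11) give $|F|\le Ce^{(1+2\delta)h}$. Set $F_n=F\,\mathbf 1\{h\le n\}$. Then $|F_n|\le Ce^{2n}$, which gives the first bound in (2) with $K=2$. Also,
$$
|F-F_n|\le Ce^{-\delta n}e^{(1+3\delta)h}.
$$

Each observed neighbor is joined to $x$ in $x+[-1,1]^d$ by a path of at most five edges that avoids the observed edges. For $x\pm e_i$ with $i\ne j$, use the path $x,\ x-e_j,\ x-e_j\pm e_i,\ x\pm e_i$. For $x+e_j$, continue from $x+e_i$ through $x+e_i+e_j$. Hence $h\le5^qm(\mathcal E_x-h)$.

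Choose $\delta$ with $4\delta\,5^qm\le1-\delta$. Then
$$
(1+3\delta)h=(1-\delta)h+4\delta h\le(1-\delta)\mathcal E_x .
$$
By (4), $\bar N_x$ is the conditional mean of $F-F_n$. For $|x-x'|>2$, the cubes around $x$ and $x'$ are disjoint. So (12), conditional independence and Proposition 1 give
$$
|\mathbb EN_xN_{x'}|\le Ce^{-2\delta n}\,\mathbb E\exp\{(1-\delta)(\mathcal E_x+\mathcal E_{x'})\}\le Ce^{-2\delta n}.
$$
Thus the model is $(\delta,2)$-predictable. Proposition 2 gives the result with $\gamma=\delta/(\delta+2)$. ∎
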